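\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The KPP front with branching noise]{An Invariance Principle for the Front of the\\ KPP Equation with Branching Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the KPP equation with branching noise has exactly one travelling wave for every supercritical growth rate. Every surviving solution with a right edge can be coupled so that it coincides with this wave near the edge, after a time that has exponential tails. This yields Brownian fluctuations for the edge. We also prove the complete convergence theorem, and that the critical equation dies out. The coupling rests on the dissipativity of the difference of two solutions behind the front.
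\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the stochastic KPP equation
\begin{equation}\label{KPP}
\partial_t u=\partial_x^2u+\theta u-u^2+\sqrt u\,\dot W\qquad\text{on }(0,\infty)\times\R,
\end{equation}
where $u=u_t(x)\ge0$, $\theta>0$, and $\dot W$ is space-time white noise. It is the scaling limit of long-range contact processes \cite{MT95}, and is known in physics as the Langevin equation of directed percolation. Mueller and Tribe \cite{MT94} found a number $\theta_c\in(0,\infty)$ such that solutions with nonzero, compactly supported initial data die out in finite time if $\theta<\theta_c$, and survive with positive probability if $\theta>\theta_c$. A solution that initially vanishes on a right half-line continues to vanish on one. Its front is therefore marked by the edge
\[
R(u_t)=\sup\{x:u_t(x)>0\}.
\]
We ask whether the front forgets the initial data, how the edge fluctuates, and what happens at $\theta_c$.

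There is a simple reason to expect loss of memory. Two solutions $w\le u$ can be coupled so that $D=u-w$ solves
\begin{equation}\label{diff}
\partial_tD=\partial_x^2D+(\theta-2w)D-D^2+\sqrt D\,\dot W'
\end{equation}
for a second white noise $\dot W'$. The term $-2wD$ ought to drive $D$ to zero. Two obstacles keep this from being a proof.
\begin{enumerate}
\item There is no damping at the edge, where $w$ vanishes. Also $R$ is discontinuous, so a small difference need not mean nearby edges.
\item When $\theta$ is close to $\theta_c$, survival by itself gives no quantitative lower bound on $w$, even far behind the edge.
\end{enumerate}

We overcome the first obstacle with an idea of Khoshnevisan, Kim, and Mueller \cite{KKM}, who compare dissipative reaction-diffusion equations on a torus with the parabolic Anderson model. They use dissipation to make two solutions close at deterministic times. They then turn closeness into equality by means of Mueller's coupling \cite{Mueller}, in which the difference feels a square-root noise, and they sum the probabilities of failure. Equation \eqref{KPP} is not dissipative when $\theta>\theta_c$. We show that \eqref{diff} is dissipative behind the front, and we run the scheme there. The result is a barrier that $D$ never crosses, with positive probability. For the second obstacle we adapt the renormalization of Bezuidenhout and Grimmett \cite{BG}, in the form presented in \cite[\S I.2]{Liggett}. Self-duality takes the place of the graphical representation and of the FKG inequality.

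The closest earlier results are as follows. Tribe \cite{Tribe} constructed a travelling wave for each $\theta>\theta_c$, and Kliem \cite{Kliem17} constructed waves from compactly supported data. Kliem \cite{Kliem19} later obtained waves with a deterministic positive speed, and a sufficient condition on the initial data for that speed to be attained. Horridge and Tribe \cite{HT} identified the translation-invariant stationary laws, and proved convergence from initial data that are spread over the whole line. To our knowledge, uniqueness of the wave, convergence to it, the central limit theorem, complete convergence, and the critical case have all remained open. We settle these five questions.

For the contact process and oriented percolation, the edge fluctuations were found by Galves and Presutti \cite{GP}, Kuczek \cite{Kuczek}, and Mountford and Sweet \cite{MoS}. Our barrier is a continuum relative of the construction in \cite{MoS}. Fronts that invade from an absorbing state $u\equiv1$, as under Wright--Fisher noise, are studied in \cite{MS,MMQ,MMR,EFHP}. In contrast, the state behind the front of \eqref{KPP} is random and has holes.

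The theorems are stated in \S\ref{sec:main} and their consequences in \S\ref{sec:cor}. Unit-time estimates occupy \S\ref{sec:facts}, the renormalization \S\ref{sec:block}, and the barrier \S\ref{sec:coupling}. The proofs are finished in \S\ref{sec:proof}.

Here is our notation. Let $\cC$ be the Polish space of continuous $g:\R\to[0,\infty)$ with $\sup_x\e^{-\lambda|x|}g(x)<\infty$ for all $\lambda>0$, topologized by these norms. We write $\P_g$ for the law of the solution with $u_0=g$, and
\[
q(g)=\P_g\{u_t=0\text{ for some }t\},\qquad \<g,h\>=\int gh,\qquad |g|=\<g,1\>.
\]
Set $R(0)=-\infty$ and $\cC_*=\{g\in\cC:R(g)\in\R\}$. For $g\in\cC_*$, the profile seen from the edge is $\hat g=g(\cdot+R(g))$. Finally, for $j\in\Z$ let
\[
\Lambda_j(x)=(1-|x-j|)_+,\qquad m_j(g)=1\wedge\<g,\Lambda_j\>,\qquad N(g)=\sum_jm_j(g).
\]
Note that $\sum_j\Lambda_j=1$. The positive constants $c,C$ may change from line to line. They may depend on $\theta$ and on parameters already fixed, but never on the initial data.

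\section{The Main Results}\label{sec:main}

A \emph{travelling wave} is a probability measure $\pi$ on $\{g\in\cC:R(g)=0\}$ with the following property: if $u_0$ has law $\pi$, then for every $t\ge0$ we have $u_t\in\cC_*$ a.s.\ and $\hat u_t$ has law $\pi$. At least one exists when $\theta>\theta_c$ \cite{Tribe}.

\begin{theorem}\label{th:main}
Let $\theta>\theta_c$. There is exactly one travelling wave $\pi$. Moreover, there are $c,C,\kappa>0$, depending only on $\theta$, for which the following holds. For every $g\in\cC_*$ one can construct a solution $u$ with $u_0=g$, a solution $u'$ with initial law $\pi$, and random variables $\tau\ge0$ and $\Delta\in\R$, such that
\begin{equation}\label{tau}
\P\{\tau>t\}\le C\e^{-ct}\qquad\forall t\ge0,
\end{equation}
and almost surely either $u_\tau=0$ or, for all $t\ge\tau$,
\begin{equation}\label{agree}
u_t\ne0,\qquad R(u_t)=R(u'_t)+\Delta,\qquad \hat u_t=\hat u_t'\ \text{ on }[-\kappa t,0].
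\end{equation}
\end{theorem}

\begin{theorem}\label{th:crit}
If $\theta=\theta_c$, then $q(g)=1$ for every compactly supported $g\in\cC$. For every such $g$, the survival probability tends to $0$ as $\theta\downarrow\theta_c$.
\end{theorem}

\begin{remark}[Nature of the coupling]
The solutions $u$ and $u'$ are driven by different noises, and $\tau$ is not a stopping time. We use only uniqueness in law for \eqref{KPP}.
\end{remark}

\section{Some consequences}\label{sec:cor}

Let $\theta>\theta_c$. The three corollaries below are proved in \S\ref{sec:proof}. The first gives exponential convergence to the wave in total variation, on a linearly growing window.

\begin{corollary}\label{cor:TV}
For all $g\in\cC_*$, all $t\ge0$, and every Borel set $A\subset\cC$ that is determined by restriction to $[-\kappa t/2,0]$,
\[
\big|\P_g\{u_t\ne0,\ \hat u_t\in A\}-(1-q(g))\pi(A)\big|\le C\e^{-ct}.
\]
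\end{corollary}

The second is the invariance principle of the title.

\begin{corollary}\label{cor:CLT}
There are $\gamma,\varsigma\in(0,\infty)$, depending only on $\theta$, such that the following holds for every $g\in\cC_*$, under $\P_g$ conditioned on survival. As $t\to\infty$,
\[
R(u_t)/t\to\gamma\quad\text{a.s.},\qquad t^{-1/2}(R(u_t)-\gamma t)\Rightarrow\mathrm N(0,\varsigma^2).
\]
Moreover, $t\mapsto n^{-1/2}(R(u_{\lfloor nt\rfloor})-\gamma nt)$ converges weakly in Skorohod space, as $n\to\infty$, to $\varsigma$ times a standard Brownian motion.
\end{corollary}

The third is the complete convergence theorem. It identifies all stationary laws, with no assumption of translation invariance.

\begin{corollary}\label{cor:CC}
There is a law $\nu$ on $\cC$ such that for every $g\in\cC$, the law of $u_t$ under $\P_g$ converges weakly to $q(g)\delta_0+(1-q(g))\nu$ as $t\to\infty$.
\end{corollary}

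\section{A Few Basic Facts}\label{sec:facts}

In this section $\theta>0$ is arbitrary.

\subsection{Known results}
We use the following properties of \eqref{KPP}.
\begin{enumerate}
\item[(F1)] Let $\alpha,\beta:[0,\infty)\to\cC$ be continuous, and add $\alpha-\beta u$ to the right side of \eqref{KPP}. For each $g\in\cC$ the new equation has a solution started from $g$, with continuous $\cC$-valued paths. Its law is unique and depends continuously on $(g,\alpha,\beta)$. The family $\{\P_g\}$ is strong Markov \cite[Theorem 2.2]{Tribe}.
\item[(F2)] (Self-duality.) If $u,v$ are independent solutions, then $\E\,\e^{-2\<u_s,v_{t-s}\>}$ does not depend on $s\in[0,t]$ \cite{HT}.
\item[(F3)] For each $t>0$, the laws $\P_g\{u_t\in\cdot\}$, $g\in\cC$, form a tight family on $\cC$ \cite[\S2]{HT}.
\item[(F4)] If $g$ has compact support, then the law of $(u_t)_{t\le1}$ is equivalent to that of the super-Brownian density, which solves \eqref{KPP} without the terms $\theta u-u^2$. This law is also continuous in $\theta$ in total variation. Both facts follow from Dawson's Girsanov theorem; see \cite[\S IV.1]{Perkins} and \cite[Theorem 2.2]{Tribe}.
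\end{enumerate}

The next coupling goes back to \cite{MT94}. We include its construction because we need both inequalities at once.

\begin{lemma}\label{lem:couple}
For $h,d\in\cC$ there are solutions $w,\tilde u,u$, started from $h,d,h+d$ respectively, such that $w$ and $\tilde u$ are independent and $w\le u\le w+\tilde u$. Their joint law is measurable in $(h,d)$.
\end{lemma}

\begin{proof}
Sample $w$. Given $w$, sample $D$ from (F1) with data $(d,0,2w)$. Given both, sample $D^*$ from (F1) with data $(0,2wD,2D)$. These conditional laws on $[0,t]$ depend only on the given paths on $[0,t]$. Hence the three noise terms are orthogonal martingale measures in the joint filtration. Adding the equations shows that $u=w+D$ solves \eqref{KPP}. It also shows that $\tilde u=D+D^*$ solves \eqref{KPP} conditionally on $w$. By uniqueness in law, $\tilde u$ is independent of $w$.
\end{proof}

In particular, $\P_g$ is stochastically increasing in $g$, and $q(h+d)\ge q(h)q(d)$.

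\subsection{Moments and supports}

\begin{lemma}\label{lem:mom}
If $t\in[1/6,1]$, or if $t\le1$ and $x\ge R(g)+1$, then
\[
\E_gu_t(x)\le C\sum_jm_j(g)\e^{-c(x-j)^2}.
\]
\end{lemma}

\begin{proof}
By Jensen's inequality, $\E_gu$ is a subsolution of $\partial_t\phi=\partial_x^2\phi+\theta\phi-\phi^2$. Let $\phi^j$ solve this PDE with data $g\Lambda_j$. Then $\sum_j\phi^j$ is a supersolution, so $\E_gu\le\sum_j\phi^j$. Dropping the quadratic term gives $\phi^j_t(x)\le C\<g,\Lambda_j\>\e^{-c(x-j)^2}$ for the stated $(t,x)$.

It remains to prove the same bound without the factor $\<g,\Lambda_j\>$. Assume $g\Lambda_j\neq0$ and let $a=R(g\Lambda_j)\in[j-1,j+1]$. The function $\theta+1/t$ is a supersolution, and so is $\theta+6/(x-a)^2$ on $x>a$. Both dominate $\phi^j$. Thus $\phi^j_t(a+1)\le\theta+6$ for all $t$. Comparison with the linear equation on $(a+1,\infty)$ now gives $\phi^j_t(x)\le C\e^{-c(x-a)^2}$ for $x\ge a+1$ and $t\le1$. The same argument applies to the left of the support. For the remaining $x$, use the bound $\theta+1/t$.
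\end{proof}

The following lemma converts a small mass into no mass. It plays the role that the coupling estimate plays in \cite{KKM}.

\begin{lemma}\label{lem:zero}
For $t\in[1/3,1]$ and $y\in[-\infty,\infty)$,
\begin{equation}\label{zero}
\P_g\{R(u_t)\le y\}\ge\exp\Big(-C\sum_jm_j(g)\e^{-c(y-j)_+^2}\Big).
\end{equation}
In particular, $\P_g\{u_t=0\}\ge\e^{-CN(g)}$. Moreover, if $y\ge R(g)+2$, then
\begin{equation}\label{exit}
\P_g\Big\{\sup_{t\le1}R(u_t)>y\Big\}\le C\sum_jm_j(g)\e^{-c(y-j)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be an independent solution, started from a function $\psi$ with compact support in $(y,\infty)$. By (F2) and Jensen's inequality,
\[
\E_g\e^{-2\<u_t,\psi\>}\ge\exp\big(-2\<\E u_{t/2},\E v_{t/2}\>\big).
\]
Lemma \ref{lem:mom} gives $\E v_{t/2}(x)\le C\e^{-c(y-x)_+^2}$, uniformly in $\psi$. Apply that lemma to $u$ as well, and let $\psi\uparrow\infty$ on $(y,\infty)$. This proves \eqref{zero}.

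For \eqref{exit}, let $\psi$ be a smooth cutoff of fixed shape, equal to $0$ on $(-\infty,y-1]$ and to $1$ on $[y-\frac12,\infty)$. For $\varepsilon>0$ set
\[
\varphi(x)=\frac{32\,\psi(x)}{\varepsilon+(y-x)_+^2}.
\]
Where $\psi=1$ we have $\varphi''\le\varphi^2/4$ a.e. Since also $\theta\varphi\le\theta^2+\varphi^2/4$, we get
\[
\varphi''+\theta\varphi-\tfrac12\varphi^2\le C\mathbf 1_{[y-1,\infty)},
\]
uniformly in $\varepsilon$. Lemma \ref{lem:mom} allows us to use $\varphi$ as a test function, by truncation and mollification. By It\^o's formula, the process
\[
X_t=\exp\Big(-2\<u_t,\varphi\>-\int_0^t\<u_s,\varphi^2\>\,\d s\Big)
\]
has drift at least $-2X_t\<u_t,\varphi''+\theta\varphi-\frac12\varphi^2\>$. As $X_0=1$ and $X\le1$,
\[
1-\E X_1\le C\int_0^1\!\int_{y-1}^\infty\E_gu_s(x)\,\d x\,\d s.
\]
When $\varepsilon\downarrow0$, $X_1\to0$ on the event in \eqref{exit}. Lemma \ref{lem:mom} finishes the proof.
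\end{proof}

By \eqref{exit}, $\sup_{t\le1}R(u_t)-R(g)$ has a Gaussian upper tail, uniformly in $g\in\cC_*$. Its exponential moment is therefore bounded, and the Markov property yields
\begin{equation}\label{spread}
\P_g\Big\{\sup_{s\le t}R(u_s)>R(g)+r\Big\}\le\e^{C(t+1)-r}\qquad\forall r,t\ge0.
\end{equation}
Each of these bounds has a mirror image for the left edge. In particular, compact supports stay compact.

\subsection{Seeds}
Fix a nonzero $F\in\cC$ with compact support. We say that $g$ has an \emph{$F$-seed at} $j\in\Z$ if $g\ge F(\cdot-j)$. Constants in this subsection depend on $F$.

\begin{lemma}\label{lem:seed}
There are $c>0$ and a positive integer $K=K(F)$ such that, for every $g\in\cC$ supported in $[-1,1]$,
\[
\P_g\{u_1\ge F,\text{ and $u_t$ is supported in $[-K,K]$ for all }t\le1\}\ge c\,(1\wedge|g|).
\]
\end{lemma}

\begin{proof}
We first claim that, for $h\ne0$, $t\in(0,1]$, $a>0$, and compact $J\subset\R$,
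\begin{equation}\label{pos}
\P_h\{u_t>a\text{ on }J\}>0.
\end{equation}
By monotonicity and (F4), it suffices to prove this for the super-Brownian density $X$ with compactly supported data. Since $\E X_t(x)>0$, every $x$ has a neighborhood on which $X_t$ exceeds some positive constant with positive probability. Finitely many of these neighborhoods cover $J$. So the sum of enough independent copies of $X_t$ exceeds $a$ on $J$ with positive probability. Now $X_t$ is a sum of a Poisson number of i.i.d.\ clusters \cite[\S II.7]{Perkins}. Adding independent copies changes only the Poisson mean, and hence gives an equivalent law. This proves \eqref{pos}.

By (F2) and \eqref{pos}, there is $c_1>0$ such that for every $h\in\cC$,
\begin{equation}\label{lap}
\E_h\big[1-\e^{-2\<u_{1/3},\Lambda_0\>}\big]=\E_{\Lambda_0}\big[1-\e^{-2\<u_{1/3},h\>}\big]\ge c_1\Big(1\wedge\int_{-1}^1h\Big).
\end{equation}
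For any $\delta>0$, the left side is at most $2\delta\,\P_h\{u_{1/3}\ne0\}+\P_h\{\<u_{1/3},\Lambda_0\>\ge\delta\}$. Let $m=1\wedge|g|$. Lemma \ref{lem:zero} gives $\P_g\{u_{1/3}\neq0\}\le Cm$. Hence, for a small fixed $\delta\in(0,1)$,
\[
\P_g\{\<u_{1/3},\Lambda_0\>\ge\delta\}\ge c_1m/2.
\]

Next suppose that $\<h,\Lambda_0\>\ge\delta$, and put $\delta'=c_1\delta/4$. Then \eqref{lap} gives $\P_h\{\<u_{1/3},\Lambda_0\>\ge\delta'\}\ge2\delta'$. By (F3), there is a compact set $\mathcal K\subset\cC\setminus\{0\}$ with $\P_h\{u_{1/3}\in\mathcal K\}\ge\delta'$ for all such $h$.

Finally, $h\mapsto\P_h\{u_{1/3}>F\text{ on }\operatorname{supp}F\}$ is lower semicontinuous by (F1), and positive on $\mathcal K$ by \eqref{pos}. It is therefore bounded below on $\mathcal K$. The Markov property now gives $\P_g\{u_1\ge F\}\ge cm$. By \eqref{exit}, the support leaves $[-K,K]$ with probability at most $Cm\e^{-cK^2}$. Choose $K$ large.
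\end{proof}

For a closed interval $I$, let $u_t^I=u_t$ if $u_s$ is supported in $I$ for all $s\le t$, and let $u^I_t=0$ otherwise.

\begin{lemma}\label{lem:indep}
Let $I_1,\dots,I_k$ be closed intervals with disjoint interiors. Let $u^1,\dots,u^k$ be independent solutions whose initial data $g_i$ are supported in $I_i$. If $g\ge\sum_ig_i$, then $u_t$ under $\P_g$ stochastically dominates $\sum_i(u^i)_t^{I_i}$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $\Phi$ be bounded, measurable, and increasing, and write $Q_s\Phi(h)=\E_h\Phi(u_s)$. Let $\sigma_i$ be the infimum of the times at which $u^i$ is not supported in $I_i$, and put $\sigma=t\wedge\min_i\sigma_i$. Until time $\sigma$ the products $u^iu^j$ vanish for $i\neq j$, so $\sum_iu^i$ solves \eqref{KPP}. Monotonicity and uniqueness in law give
\[\textstyle
Q_t\Phi(g)\ge\E\,Q_{t-\sigma}\Phi\big(\sum_iu^i_\sigma\big).
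\]
On $\{\sigma<t\}$, delete the summands with $\sigma_i=\sigma$. This can only decrease the right side. Now apply the induction hypothesis and the strong Markov property at $\sigma$.
\end{proof}

For every $J\subset\Z$ it follows that
\begin{equation}\label{many}
\P_g\{u_1\text{ has no $F$-seed in }J\}\le\exp\Big(-c_F\sum_{j\in J}m_j(g)\Big),
\end{equation}
where $c_F>0$. Indeed, we may assume that $J$ is finite. One residue class modulo $2K$ carries a fraction $1/(2K)$ of the sum. For $j\in J$ in that class, apply Lemmas \ref{lem:seed} and \ref{lem:indep} to $g\Lambda_j$ and $[j-K,j+K]$.

\section{A Block Construction}\label{sec:block}

Throughout this section we assume that $q(g)<1$ for some compactly supported $g$. Given $f\in\cC$ and an integer $L$, let
\[
Z_i=\{j\in\Z:|j-10Li|\le2L\}.
\]
We say that $g$ \emph{occupies} $i\in\Z$ if it has an $f$-seed in $Z_i\cup Z_{i+1}$.

\begin{proposition}\label{pr:block}
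For every $p<1$ there are positive integers $L,\sT$ and an even, compactly supported $f\in\cC$, with $f\ge1$ on $[-2,2]$, that have the following property. Let $A$ be a finite set of integers of the same parity, all occupied by $g$. Then, under $\P_g$, the set
\[
\{i\in A:\ u_{\sT}\text{ has $f$-seeds in both $Z_i$ and }Z_{i+1}\}
\]
stochastically dominates the set that retains each point of $A$ independently with probability $p$. The same $(f,L,\sT)$ works for all parameters close enough to $\theta$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ with $157\varepsilon<1-p$. By L\'evy's zero-one law, $q(u_n)$ converges a.s.\ to the indicator of extinction. So $q$ takes arbitrarily small values on compactly supported functions. By monotonicity we can choose $f$ of the stated form with $q(f)<\varepsilon^4$. ``Seed'' now means $f$-seed.

Let $L$ be large and $\chi=\sum_{|j|\le L}\Lambda_j$. Define a Markov chain as follows. Start from $U_0=f$. Let $U_n^-$ be the result of running \eqref{KPP} for unit time from $U_{n-1}$, and set $U_n=\chi U_n^-$. The masses removed on the two sides are
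\[
S_n^\pm=\sum_{k=1}^n\ \sum_{\pm j>L}\<U_k^-,\Lambda_j\>,\qquad S_n=S_n^++S_n^-.
\]
For fixed $n$, the chain agrees with a solution up to time $n$, and $S_n=0$, with probability tending to one as $L\to\infty$.

\emph{Step 1: A correlation inequality.} For bounded $\phi=(\phi_1,\dots,\phi_n)\in\cC^n$, let $\mathcal L(\phi)=\E\exp(-2\sum_k\<U_k^-,\phi_k\>)$. We claim that
\begin{equation}\label{FKG}
\mathcal L(\phi+\psi)\ge\mathcal L(\phi)\mathcal L(\psi).
\end{equation}
Put $\phi_0=0$ and $V_n^\phi=\phi_n$. For $k<n$, obtain $V^\phi_k$ by running \eqref{KPP} for unit time from $V^\phi_{k+1}$, multiplying by $\chi$, and adding $\phi_k$. Since $\chi f=f$, applying (F2) $n$ times gives $\mathcal L(\phi)=\E\exp(-2\<f,V_0^\phi\>)$. By Lemma \ref{lem:couple} and backward induction, $V_k^{\phi+\psi}$ is stochastically dominated by the sum of independent copies of $V_k^\phi$ and $V_k^\psi$. This proves \eqref{FKG}.

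\emph{Step 2: Mass on the boundary.} By Lemmas \ref{lem:couple} and \ref{lem:zero}, there is $C_0$ such that $q(h+d)\ge q(h)\e^{-C_0|d|}$ for all $h,d$. Because $q(u_t)$ is a martingale, $q(U_n)\e^{-C_0S_n}$ is a supermartingale. It dominates $\e^{-C_0(|U_n|+S_n)}$.

Let $\lambda\in(0,C_0]$. Its value is chosen in Step 3 and depends only on $(f,\varepsilon)$. The $(\lambda/C_0)$-th power of our supermartingale is again a supermartingale. Since $\E_f[q(u_n)^{\lambda/C_0}]\to q(f)<\varepsilon^4$, there is $n_0\geq1$ such that for all large $L$,
\begin{equation}\label{bdry}
\E\,\e^{-\lambda(|U_n|+S_n)}\le\E\big[q(U_{n_0})^{\lambda/C_0}\big]\le\varepsilon^4\qquad\forall n\ge n_0.
\end{equation}

Let $T$ be the first $n\ge n_0$ with $\E\,\e^{-\lambda|U_n|}>\varepsilon^2$. By Lemma \ref{lem:zero}, the chain dies in each step with conditional probability at least $\e^{-CL}$. So $T\le\e^{C'L}$ for large $L$. By \eqref{bdry}, $T\to\infty$ as $L\to\infty$.

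Combining \eqref{FKG} and \eqref{bdry} gives $\E\,\e^{-\lambda S_T}\le\varepsilon^2$. Let $\chi^+=\frac12\Lambda_0+\sum_{j>0}\Lambda_j$. Reflection symmetry and a second use of \eqref{FKG} yield
\begin{equation}\label{sqrt}
\E\,\e^{-\lambda S_T^+}\le\varepsilon,\qquad \E\,\e^{-\lambda\<U_n,\chi^+\>}\le\varepsilon\quad(n_0\le n<T).
\end{equation}

\emph{Step 3: From mass to seeds.} Let $r=L^{2/3}$. We claim that, for large $L$, each of the following events has probability at least $1-3\varepsilon$:
\begin{enumerate}
\item[(a)] for some $n\le T$, $U_n^-$ has a seed in $[L-r,L+1]$;
\item[(b)] for a prescribed $n\in[n_0,T)$, $U_n^-$ has a seed in $[-r,L+1]$.
\end{enumerate}
For (a), put $a_n=\sum_{L-r\le j\le L+1}m_j(U_{n-1})$ and $a=\sum_{n\le T}a_n$. Fix $M>0$. By \eqref{many}, the indicator that no such seed has appeared by time $n$, multiplied by $\exp(c_f\sum_{k\le n}a_k)$, is a supermartingale. Hence
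\[
\P\{\text{(a) fails},\ a>M\}\le\e^{-c_fM}.
\]
By Lemma \ref{lem:mom}, the conditional mean of $S_n^+-S_{n-1}^+$ given the past is at most $Ca_n+C\e^{-cr^2}$. For large $L$ we have $CT\e^{-cr^2}\le1$. Summing over those $n$ with $a_1+\dots+a_n\le M$, which is a predictable condition, gives
\[
\P\{a\le M,\ S_T^+>1/\lambda\}\le\lambda(CM+1).
\]
Also $\P\{S_T^+\le1/\lambda\}\le\e\varepsilon$ by \eqref{sqrt}. Choose $M$, and then $\lambda$, so that $\e^{-c_fM}+\lambda(CM+1)\le\varepsilon/4$. This proves (a). The proof of (b) is the same, with the single time $n$, the mass $\<U_n,\chi^+\>$, and the range $-r\le j\le L+1$.

\emph{Step 4: Steering.} Put $\sT=13T$. Let $\bar U$ be defined like $U$, but with the cutoff $\sum_{-4L\le j\le14L}\Lambda_j$, and started from a single seed in $Z_0\cup Z_1$. Whenever $\bar U$ has a seed at $x\in[-2L,12L]$, its future dominates the translate of $U$ by $x$. By the strong Markov property we can thus make successive moves of types (a) and (b), or their mirror images. Each fails with conditional probability at most $3\varepsilon$.

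Fix a target $z\in\{0,10L\}$. Make moves of type (a) toward $z$ until the seed is within $L$ of $z$. These moves do not overshoot, and at most $12$ are needed when $L$ is large. The time left until $\sT$ lies in $[T,13T]$. Since $T\to\infty$, that time is a sum of $14$ integers in $[n_0,T)$. Spend it on $14$ moves of type (b), each directed toward $z$. During these moves the distance to $z$ stays below $L+1+14r\le2L$. All seeds used are therefore centered in $[-2L,12L]$, and the cutoff does not affect them. Taking both targets into account, $\bar U_{\sT}$ has seeds in $Z_0$ and in $Z_1$ with probability at least $1-156\varepsilon$.

\emph{Step 5: Independence.} In each step of $\bar U$, replace $u_1$ by $u_1^I$, where $I=[-5L,15L]$. By \eqref{exit}, this changes the outcome with probability at most $C\sT\e^{-cL^2}$, which is less than $\varepsilon$ for large $L$. Fix such an $L$. The modified chain succeeds with probability greater than $p$, from each of the finitely many starting seeds. By (F4), this remains true for parameters near $\theta$.

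The intervals $I+10Li$, $i\in A$, have disjoint interiors. Apply Lemma \ref{lem:indep} on each of the $\sT$ unit time intervals. It shows that $u_{\sT}$ dominates a sum of independent modified chains, one for each $i\in A$. This proves the proposition.
\end{proof}

Let $\xi$ denote oriented bond percolation with parameter $p'$. Thus $\xi_0=\{0\}$, and each $i\in\xi_n$ places each of $i-1$ and $i+1$ in $\xi_{n+1}$ independently with probability $p'$. We fix $p'<1$ so close to $1$ that
\begin{equation}\label{perc1}
\P\{\xi\text{ survives}\}\ge\tfrac12,\qquad\P\{\xi_n\ne\varnothing,\ \xi\text{ dies out}\}\le C\e^{-cn},
\end{equation}
and such that, for even $n$ and every set $A$ of $\ell$ even integers in $[-n/2,n/2]$,
\begin{equation}\label{perc2}
\P\{\xi_n\ne\varnothing,\ \#(\xi_n\cap A)<\tfrac34\ell\}\le C\e^{-c\ell}.
\end{equation}
These bounds follow from \cite[\S\S3, 8, 10--12]{Durrett}. For \eqref{perc2}, recall that between its extreme points $\xi_n$ agrees with the process started from $2\Z$. The probability that $\xi_n$ is nonempty but its extreme points do not enclose $[-n/2,n/2]$ is exponentially small. By duality and the contour bound, the process started from $2\Z$ misses $k$ given even sites with probability at most $C\eta^k$, where $\eta\to0$ as $p'\to1$. A union bound over the subsets of $A$ gives \eqref{perc2}.

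From now on $(f,L,\sT)$ is given by Proposition \ref{pr:block} with $p=1-(1-p')^2$. Seeds in both $Z_i$ and $Z_{i+1}$ occupy both $i-1$ and $i+1$. So if $u_s$ occupies $i$, we can \emph{attach} to $u$ a copy of $\xi$ such that $u_{s+n\sT}$ occupies every point of $i+\xi_n$, for all $n$. To do so, realize the domination one step at a time, using independent extra randomness at the times $s+n\sT$. Both processes keep their Markov properties in the enlarged filtration.

\begin{proof}[Proof of Theorem \ref{th:crit}]
Suppose that some compactly supported solution survives with positive probability at $\theta_c$. By Proposition \ref{pr:block}, we can attach $\xi$ to the solution started from $f$ for some parameter less than $\theta_c$. That solution survives with probability at least $1/2$, a contradiction. For the second claim, (F4) shows that $\P_g\{u_n\ne0\}$ is continuous in $\theta$. Its decreasing limit in $n$ is upper semicontinuous and vanishes at $\theta_c$.
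\end{proof}

\section{A Coupling Estimate Behind the Front}\label{sec:coupling}

For the rest of the paper $\theta>\theta_c$. Fix a compactly supported $F\in\cC$ with $F\ge f(\cdot-j)$ for all integers $|j|\le14L$. A function with an $F$-seed occupies some even integer.

\subsection{Growth}
Call $g$ \emph{$\ell$-full} if it occupies at least $\frac34\ell$ of the integers $0,2,\dots,2\ell-2$.

\begin{lemma}\label{lem:overlap}
If $g$ and $h$ are $\ell$-full, then $\E_g\e^{-2\<u_1,h\>}\le\e^{-c\ell}$.
\end{lemma}

\begin{proof}
At least $\ell/2$ even integers are occupied by both functions. Each gives a point $x\in\Z$ such that $g\ge\Lambda_x$ and $h$ has an $f$-seed within $14L$ of $x$. Keep at least $c\ell$ of these points, with mutual distances at least $2K(F)$. By Lemmas \ref{lem:seed} and \ref{lem:indep}, $\<u_1,h\>/\<f,f\>$ dominates a binomial variable with at least $c\ell$ trials and a fixed positive success probability.
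\end{proof}

\begin{lemma}\label{lem:growth}
There is $\delta>0$ such that, whenever $1\le\ell\le\delta t$ and $g$ is supported in $[-\delta t,\delta t]$,
\[
\P_g\{u_t\ne0,\ u_t\text{ is not $\ell$-full}\}\le C\e^{-c\ell}.
\]
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Call the nonnegative elements of $t+2\sT\Z$ grid times. We proceed in rounds, beginning at the first grid time. A round starts by waiting until the next grid time. If $u$ is then $0$, the round is final. If $u$ is nonzero and occupies no even integer, the round ends. Otherwise we attach $\xi$ at an occupied even integer. The round then ends at the first grid time at which $\xi$ is empty, and it is final if $\xi$ survives.

Apply Lemma \ref{lem:zero} and \eqref{many} to the last unit of the waiting time. They show that $u$ dies or acquires an $F$-seed with conditional probability at least
\[
\inf_{N\ge0}\max\{\e^{-CN},1-\e^{-c_FN}\}>0.
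\]
By \eqref{perc1} and Lemma \ref{lem:rounds} of the appendix, the wait in the final round is over by time $\delta t$, except with probability $C\e^{-c\delta t}$. By \eqref{spread}, the support stays in $[-C_1\delta t,C_1\delta t]$ until time $\delta t$, except with probability $C\e^{-\delta t}$. Here $C_1$ does not depend on $\delta$.

Consider a copy of $\xi$ attached within these limits of space and time. By time $t$ it has run for an even number $n\ge(1-\delta)t/\sT$ of steps. If $\delta$ is small, the integers $0,2,\dots,2\ell-2$ all lie within $n/2$ of its starting point. By \eqref{perc2}, the conditional probability that this copy is alive at time $t$ while $u_t$ is not $\ell$-full is at most $C\e^{-c\ell}$. The expected number of attached copies is at most $2$, so the lemma follows.
\end{proof}

\subsection{Dissipation}
All couplings below are built one unit of time at a time, and $\sF_n$ denotes everything constructed by time $n$. Given $\sF_n$, each component evolves on $[n,n+1]$ as a solution started from its current value. Each component therefore has the law of a solution.

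By an \emph{ordered pair} we mean solutions $w\le u$ that are coupled on each $[n,n+1]$ by Lemma \ref{lem:couple}, with $h=w_n$ and $d=u_n-w_n$. Write $D=u-w$. When $w_0\ge f$, we attach $\xi$ to $w$ at the origin at time $0$, and set
\[
\mathbf A_n=\{\xi_{\lfloor n/\sT\rfloor}\ne\varnothing\}\in\sF_n.
\]

\begin{proposition}\label{pr:diss}
There is $\delta'>0$ such that, for every ordered pair with $w_0\ge f$,
\[
\E[m_j(D_n);\mathbf A_n]\le C\e^{-cn}\qquad\text{whenever }|j|\le\delta'n.
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Let $s$ be the largest multiple of $2\sT$ that is at most $n/2$. Put $t=n-s-1$ and $\ell=\lfloor\delta'n\rfloor$. Choose $\delta'$ so small that $\delta'n+1\le\delta t$ and $2\ell\le s/(2\sT)$.

For $\eta\in(0,1]$, let $v$ be an independent solution started from $\eta\Lambda_j$, and set
\[
X=\e^{-2\eta\<w_n,\Lambda_j\>}-\e^{-2\eta\<u_n,\Lambda_j\>}\ge0.
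\]
Condition on $\sF_s$ and apply (F2) to each term. Since $\mathbf A_n\subset\mathbf A_s$,
\begin{align*}
\E[X;\mathbf A_n]&\le\E\big[\e^{-2\<w_s,v_{t+1}\>}-\e^{-2\<u_s,v_{t+1}\>};\mathbf A_s\big]\\
&\le\E\big[\e^{-2\<w_s,v_{t+1}\>};\mathbf A_s\cap\{v_t\ne0\}\big].
\end{align*}
On the last event, $w_s$ and $v_t$ are both $\ell$-full, apart from a set of probability $C\e^{-c\ell}$. This follows from \eqref{perc2} for $w_s$ and from Lemma \ref{lem:growth} for $v_t$. Lemma \ref{lem:overlap} now gives
\[
\E[X;\mathbf A_n]\le C\e^{-2c_2n}
\]
for some $c_2>0$, uniformly in $\eta$.

If $\eta\<w_n,\Lambda_j\>\le1$, then $X\ge c\eta\,m_j(D_n)$. The opposite event has probability at most $C\eta$, by Lemma \ref{lem:mom} and the Markov property. Thus
\[
\E[m_j(D_n);\mathbf A_n]\le C\eta^{-1}\e^{-2c_2n}+C\eta.
\]
Take $\eta=\e^{-c_2n}$.
\end{proof}

\subsection{The barrier}
Let $K=K(f)$ be as in Lemma \ref{lem:seed}.

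\begin{proposition}\label{pr:barrier}
There are $b\ge K$ and $\kappa>0$ with the following property. Suppose that $g,g'\ge\Lambda_0$ and $R(g),R(g')\le K$. Then there are coupled solutions $u,u'$ started from $g,g'$, and an $(\sF_n)$-stopping time $\zeta$, such that:
\begin{enumerate}
\item $\P\{\zeta=\infty\}\ge c$ and $\P\{n\le\zeta<\infty\}\le C\e^{-cn}$;
\item on $\{\zeta=\infty\}$, we have $u_t=u_t'$ on $[b,\infty)$ for all $t\ge1$;
\item $\P\{\zeta=\infty,\ R(u_t)\le b+2\kappa t\text{ for some }t\ge s\}\le C\e^{-cs}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start a solution $w$ from $\Lambda_0$. On each unit time interval, first sample $w$. Then sample $u$ and $u'$ conditionally independently, so that $(w,u)$ and $(w,u')$ are ordered pairs. Let $D=u-w$ and $D'=u'-w$.

\emph{The first step.} A constant $K_1>0$ will be chosen below. By Lemma \ref{lem:couple} and \eqref{spread}, we can take $K_2\ge K$ so large that
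\[
R(D_1)\vee R(D_1')\le K_2-K_1
\]
has probability at least $1/2$, conditionally on $(w_t)_{t\le1}$. By \eqref{pos}, this event and $\{w_1\ge f(\cdot-K_2)\}$ occur together with probability at least $c$. If they do not, put $\zeta=1$. If they do, move the space-time origin to $(1,K_2)$. In the new coordinates,
\[
w_0\ge f,\qquad R(D_0)\vee R(D_0')\le-K_1.
\]
Attach $\xi$ to $w$. We work in these coordinates, conditionally on the first step.

\emph{The later steps.} Say that $D$ has a \emph{breach} at step $n\geq0$ if
\[
R(D_{n+1})>0\qquad\text{or}\qquad\sup_{n\le t\le n+1}R(D_t)>2.
\]
If there has been no earlier breach, then $R(D_n)\le0$. On $[n,n+1]$ the difference is dominated by a solution started from $D_n$. So \eqref{zero} and \eqref{exit} bound the conditional probability of a breach by $C\sum_{j\le0}m_j(D_n)\e^{-cj^2}$. Use Proposition \ref{pr:diss} for $|j|\le\delta'n$, and $m_j\le1$ for the other $j$. We obtain
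\begin{equation}\label{breach}
\P\big(\mathbf A_n\cap\{\text{the first breach of $D$ is at step }n\}\big)\le C\e^{-cn},
\end{equation}
with constants that do not depend on $K_1$. The same bound holds for $D'$.

Choose $n_1$ so that the right side of \eqref{breach}, summed over $n\ge n_1$, is at most $1/16$. The proof of \eqref{spread} applies to $D$, by the same domination. So a breach before step $n_1$ has probability at most $\e^{C(n_1+1)-K_1}$. Choose $K_1$ to make this at most $1/16$.

Let $\zeta$ be the first integer time by which $\xi$ has died or one of $D,D'$ has had a breach. By \eqref{perc1}, the probability that this never happens is at least $\frac12-\frac4{16}=\frac14$. The tail bound in (1) follows from \eqref{perc1} and \eqref{breach}. When there is no breach, $u=w=u'$ on $[2,\infty)$ at all times. This proves (2), with $b=K_2+2$.

\emph{The position of the edge.} Apply \eqref{perc2} with $n=2k$ to the even integers in $[k/2,k]$. It gives
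\[
\P\{\xi\text{ survives},\ R(w_{2k\sT})\le2k\}\le C\e^{-ck}.
\]
Now stop $w$ at the first $t\ge2(k-1)\sT$ with $R(w_t)\le k$. This is the hitting time of a closed subset of $\cC$. By the strong Markov property and \eqref{spread}, the probability that it occurs by time $2k\sT$ while $R(w_{2k\sT})>2k$ is at most $C\e^{-k}$. Sum these two bounds over $k$ and use $u\ge w$. This proves (3) for any $\kappa<1/(4\sT)$.
\end{proof}

\section{Proof of Theorem \ref{th:main} and its corollaries}\label{sec:proof}

The plan is to wait until both solutions have a seed near their edges, align the seeds, and try to build a barrier. If the attempt fails, we start again.

\subsection{Seeds near the edge}
Call $g\in\cC_*$ \emph{ready} if there is $x\in\R$ such that $g\ge f(\cdot-x)$ and $R(g)\le x+K$. Let $x(g)$ be the largest such $x$.

\begin{lemma}\label{lem:ready}
For all $g\in\cC_*$, $\P_g\{u_1\text{ is ready}\}\ge c\,\P_g\{u_1\ne0\}$.
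\end{lemma}

\begin{proof}
Write $m_j=m_j(g)$ and $\mathbf B_j=\{u_1\ge f(\cdot-j),\ R(u_1)\le j+K\}$. Use Lemma \ref{lem:couple} with $h=g\Lambda_j$ and $d=g-h$. Apply Lemma \ref{lem:seed} to the solution from $h$, and \eqref{zero} to the independent solution from $d$. This gives
\[
\P_g(\mathbf B_j)\ge c\,m_j\exp\Big(-C\sum_{i>j}m_i\Big).
\]
On $\mathbf B_j$ we have $j\le R(u_1)\le j+K$, so at most $K+1$ of these events occur at once. Also $m_j=0$ for large $j$. Comparing the sum over $j$ with an integral yields
\[
\P_g\{u_1\text{ is ready}\}\ge\frac c{K+1}\int_0^{N(g)}\e^{-Cs}\,\d s\ge c'(1\wedge N(g)).
\]
Finally, $\P_g\{u_1\ne0\}\le C(1\wedge N(g))$ by Lemma \ref{lem:zero}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Let $g,g'\in\cC_*$ with $q(g')=0$. We couple solutions $u,u'$ started from $g,g'$ in rounds. At the start of a round, run them independently for unit time, and call the resulting time $n$.
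\begin{itemize}
\item If $u_n=0$, the round is final.
\item If $u_n$ and $u_n'$ are both ready, continue with the coupling of Proposition \ref{pr:barrier} for $u_n(\cdot+x(u_n))$ and $u_n'(\cdot+x(u'_n))$, translating each solution back. The round ends at time $n+\zeta$, and it is final if $\zeta=\infty$.
\item In all other cases the round ends at time $n$.
\end{itemize}
The solution $u'$ never dies. So Lemma \ref{lem:ready} and Proposition \ref{pr:barrier}(1) verify the hypotheses of Lemma \ref{lem:rounds}. The value $\sigma$ of $n$ in the final round therefore has an exponential tail, uniformly in $g$ and $g'$.

If $u_\sigma=0$, put $\tau=\sigma$ and $\Delta=0$. Otherwise let $x=x(u_\sigma)$ and $\Delta=x-x(u'_\sigma)$. Proposition \ref{pr:barrier}(2) gives
\begin{equation}\label{same}
u_t(y)=u_t'(y-\Delta)\qquad\forall y\ge x+b,\ t\ge\sigma+1.
\end{equation}
Let $\rho=\sup\{s\ge0:R(u_{\sigma+s})\le x+b+2\kappa s\}$. The expected number of rounds is bounded, so Proposition \ref{pr:barrier}(3) shows that $\rho$ has a uniform exponential tail. Thus $\tau=2\sigma+\rho+1$ satisfies \eqref{tau}. For $t\ge\tau$,
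\begin{equation}\label{advance}
R(u_t)>x+b+\kappa t\ge R(u_\sigma)+\kappa t.
\end{equation}
Together, \eqref{same} and \eqref{advance} imply \eqref{agree}.

The construction is measurable in $(g,g')$. Every travelling wave is carried by $\{q=0\}$, so we may draw $g'$ from any travelling wave $\pi$. This gives the coupling in the theorem. If we also draw $g$ from a travelling wave $\pi'$ and let $t\to\infty$, we find that $\pi$ and $\pi'$ have the same marginal on every interval $[-r,0]$. Hence $\pi=\pi'$.\qed

\subsection{Proof of Corollary \ref{cor:TV}}
Let $s=t/2$. For $h\in\cC_*$, Theorem \ref{th:main} gives
\[
|\P_h\{u_s\ne0,\ \hat u_s\in A\}-\pi(A)|\le C\e^{-cs}+q(h).
\]
A solution that dies has died by time $\tau$. Therefore
\begin{equation}\label{late}
\E_g[q(u_s);u_s\ne0]=\P_g\{u_s\neq0\}-(1-q(g))\le C\e^{-cs}.
\end{equation}
Apply the Markov property at time $s$, with $h=u_s$.\qed

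\subsection{Proof of Corollary \ref{cor:CLT}}
Suppose first that $u_0$ has law $\pi$, and let $Y_n=R(u_{n+1})-R(u_n)$. The sequence $(\hat u_n,Y_n)$ is stationary. It is ergodic because, by Corollary \ref{cor:TV}, $\pi$ is the only invariant law of the chain $(\hat u_n)$.

\emph{Moments.} By \eqref{exit} and the Markov property, $\E\exp(\sum_{k<n}(Y_k)_+)\le\e^{Cn}$. On $\{\tau\le n\}$, \eqref{advance} gives
\[
Y_n\ge R(u_\sigma)-R(u_n)\ge-\sum_{k<n}(Y_k)_+.
\]
By stationarity, $\P\{Y_0\le-r\}\le C\e^{-cn}+\e^{Cn-r}$ for every $n$. Taking $n$ to be a small multiple of $r$ shows that $|Y_0|$ has an exponential tail.

For large $r$, the strong Markov property and \eqref{spread} give
\[
\P\Big\{\inf_{t\le1}R(u_t)\le-r\Big\}\le2\P\{Y_0\le-r/2\}.
\]
So $\sup_{t\le1}|R(u_t)|$ also has an exponential tail. By the Borel--Cantelli lemma,
\begin{equation}\label{osc}
R(u_t)-R(u_{\lfloor t\rfloor})=O(\log t)\quad\text{a.s.}
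\end{equation}
The ergodic theorem now gives $R(u_t)/t\to\gamma:=\E Y_0$, and \eqref{advance} gives $\gamma\ge\kappa$.

\emph{A martingale.} We use Gordin's method \cite{Gordin}. Couple $u$ as above with a second wave $u'$, where $u'_0$ is independent of $u_0$, and let $Y_n'$ denote its increments. Then $\E[Y_n-\gamma\mid u_0]=\E[Y_n-Y_n'\mid u_0]$. The $L^2$ norm of this variable is at most $2\|Y_0\|_4\,\P\{\tau>n\}^{1/4}$. Hence $H(g)=\sum_{n\ge0}\E_g[Y_n-\gamma]$ converges in $L^2(\pi)$, and
\[
M_n=R(u_n)-\gamma n+H(\hat u_n)
\]
is a martingale with stationary, ergodic, square-integrable increments. By stationarity, $\max_{k\le n}|H(\hat u_k)|=o(\sqrt n)$ a.s. The martingale invariance principle \cite[Theorem 18.3]{Bill} and \eqref{osc} give both weak limits, with $\varsigma^2=\E(M_1-M_0)^2$.

\emph{Positivity of $\varsigma$.} Start two solutions $u,u'$ from the same random $g$ with law $\pi$. By Lemma \ref{lem:ready} and stationarity, $g$ is ready with positive probability. In that case apply Proposition \ref{pr:barrier} to $g(\cdot+x(g))$ and $g(\cdot+x(g)+1)$, and translate back. This is allowed because $f\ge1$ on $[-2,2]$. If $g$ is not ready, run the solutions independently. On an event of probability $p_0>0$ we then have, for every $r$ and all sufficiently large $n$,
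\[
R(u_n')-R(u_n)=1,\qquad\hat u_n=\hat u_n'\ \text{ on }[-r,0].
\]

Suppose that $\varsigma=0$. Then both martingales are constant and equal to $H(g)$, so
\[
R(u'_n)-R(u_n)=H(\hat u_n)-H(\hat u_n').
\]
Let $H_r$ be the conditional expectation of $H$ under $\pi$, given the restriction to $[-r,0]$. Both $\hat u_n$ and $\hat u_n'$ have law $\pi$. Letting $n\to\infty$ gives $p_0\le2\pi\{|H-H_r|\ge1/2\}$. The right side tends to $0$ as $r\to\infty$, a contradiction.

\emph{General initial data.} Let $g\in\cC_*$. Then $q(g)<1$ by \eqref{pos}, since $q(f)<1$. By \eqref{agree}, the law of large numbers and \eqref{osc} hold a.s.\ on survival. Let $\Gamma_n$ be the rescaled path in the statement, $B$ a standard Brownian motion, and $\Phi$ a bounded continuous functional. For every $h\in\cC_*$, Theorem \ref{th:main} gives
\[
\limsup_{n\to\infty}\big|\E_h[\Phi(\Gamma_n);\text{survival}]-\E\Phi(\varsigma B)\big|\le\|\Phi\|_\infty\,q(h).
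\]
Apply this with $h=u_s$ for a fixed integer $s$. Discarding the first $s$ units of time does not affect the limit. Then let $s\to\infty$ and use \eqref{late}.\qed

\subsection{Proof of Corollary \ref{cor:CC}}
Let $\phi\in\cC$ have compact support, and let $u,v$ be independent solutions started from $g,\phi$. By (F2),
\[
\E_g\e^{-2\<u_{2s+1},\phi\>}=\E\,\e^{-2\<u_{s+1},v_s\>}.
\]
The last integrand equals $1$ if $u_s=0$ or $v_s=0$. If $g$ has compact support, Lemmas \ref{lem:overlap} and \ref{lem:growth} show that the remaining event contributes $o(1)$ as $s\to\infty$. Therefore
\begin{equation}\label{CC}
\lim_{t\to\infty}\E_g\e^{-2\<u_t,\phi\>}=q(g)+(1-q(g))q(\phi).
\end{equation}

For general $g$, the same identity bounds the lower limit from below by the right side of \eqref{CC}. By monotonicity, the matching upper bound follows once we show that $q(g_k)\to q(g)$, where $g_k=g\sum_{|j|\le k}\Lambda_j$. If $N(g)<\infty$, then $N(g-g_k)\to0$, and
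\[
q(g_k)\ge q(g)\ge q(g_k)\e^{-CN(g-g_k)}.
\]
If $N(g)=\infty$, then \eqref{many} gives $\limsup_kq(g_k)\le q(h)$ for every compactly supported $h$. We saw in \S\ref{sec:block} that $q(h)$ can be arbitrarily small. So $q(g_k)\to0=q(g)$.

Thus \eqref{CC} holds for every $g\in\cC$. The laws of $u_t$, $t\geq1$, are tight by (F3), and Laplace functionals determine their limit points. Let $\nu$ be the limit for $g\equiv1$. Since $q(1)=0$, we have $\int\e^{-2\<h,\phi\>}\nu(\d h)=q(\phi)$. The corollary now follows from \eqref{CC}.\qed

\appendix
\section{}

The following standard restart estimate was used twice.

\begin{lemma}\label{lem:rounds}
Consider successive rounds that continue until one of them is final. Suppose that, conditionally on the history at its start, each round is final with probability at least $c$, and its duration $X$ satisfies $\P\{X\ge n,\text{ not final}\}\le C\e^{-cn}$. Then the expected number of rounds is at most $1/c$. Moreover, the total duration $S$ of the rounds before the final one has an exponential tail, with constants that depend only on $(c,C)$.
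\end{lemma}

\begin{proof}
The number of rounds is dominated by a geometric variable. For small $\lambda=\lambda(c,C)>0$, the conditional expectation of $\e^{\lambda X}\mathbf 1_{\{\text{not final}\}}$ is at most $1-c/2$. Hence $\E\,\e^{\lambda S}\le\sum_{k\ge0}(1-c/2)^k=2/c$.
\end{proof}

\end{document}
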